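\documentclass[leqno,10pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}
\def\R{\mathbb{R}}\def\A{\mathbb{A}}\def\B{\mathbb{B}}\def\PP{\mathbb{P}}
\def\ol#1{\overline{#1}}\def\ot{\otimes}\def\ii{\mathbf{i}}
\def\fo{\mathfrak{o}}\def\fl{\mathfrak{l}}\def\Zb{\breve{\Z}_\ell}
\def\sS{\mathscr{S}}\def\sM{\mathscr{M}}\def\sL{\mathscr{L}}\def\sE{\mathscr{E}}\def\sO{\mathscr{O}}
\def\bchi{{\boldsymbol\chi}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Alb}{Alb}
\def\SU{\mathrm{SU}}\def\UU{\mathrm{U}}\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}
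\def\Sh{\mathrm{Sh}}\def\Ha{\mathrm{Ha}}\def\Chow{\mathbf{Chow}}

\begin{document}

\title{Integral motivic relations among Gauss and Jacobi sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every multiplicative relation among Gauss and Jacobi sums of order $d$ in characteristic $p$ comes, over the algebraic closure, from an isomorphism of Chow motives with denominators only at the primes dividing $6pd$. Otsubo and Yamazaki lifted the classical relations with coefficients in a field. We also obtain the integral Hodge conjecture for all Fermat varieties of degree $d$ after inverting $6d$, its analogue for CM abelian varieties, and the corresponding cases of the integral Tate conjecture. The main step is a non-vanishing theorem modulo $\ell$ for Hermitian modular forms of weight three at CM points which need not be ordinary.
\end{abstract}

\subjclass[2020]{14C15 (Primary) 11L05, 14C30, 14G35 (Secondary)}
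\keywords{Gauss sums, Jacobi sums, Chow motives, integral Hodge conjecture, theta series, Hecke orbits}

\maketitle

\section{Introduction}

Fix a finite field $\kappa$ of characteristic $p$ with $q$ elements, a divisor $d$ of $q-1$, and put $\zeta_k=e^{2\pi\ii/k}$, where $\ii=\sqrt{-1}$. Let $\psi$ be a non-trivial character of $\kappa$, and let $\chi,\chi_1,\dots,\chi_n$ be non-trivial characters of $\mu_d\subset\kappa^*$ with $\chi_1\cdots\chi_n\neq1$. Write $\bchi=(\chi_1,\dots,\chi_n)$. The Gauss and Jacobi sums are
\[
g(\psi,\chi)=-\sum_{m\in\kappa^*}\psi(m)\chi(m^{\frac{q-1}{d}}),\qquad
j(\bchi)=(-1)^{n-1}\sum_{m_i\in\kappa^*,\ \sum m_i=1}\ \prod_{i=1}^n\chi_i(m_i^{\frac{q-1}{d}}).
\]
Let $A_d$ be the smooth projective Artin-Schreier curve $x^q-x=y^d$. For $c\in\kappa^*$, let $F_d^{(n)}\langle c\rangle$ be the Fermat variety $u_1^d+\dots+u_n^d=cu_0^d$, written $F_d^{(n)}$ if $c=1$. The actions of $\kappa\times\mu_d$ and $\mu_d^n$ cut out Chow motives
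\begin{equation}\label{eq:basic}
h(A_d)^{(\psi,\chi)},\qquad h(F_d^{(n)}\langle c\rangle)^{\bchi}
\end{equation}
of rank one. Their Frobenius eigenvalues are $g(\psi,\chi)$ and $\chi_1\cdots\chi_n(c^{\frac{q-1}{d}})j(\bchi)$. Otsubo and Yamazaki \cite[Theorem 1.1]{OT} lifted the following two relations to isomorphisms of motives with coefficients in a cyclotomic field:
\begin{itemize}
\item the factorization $\prod_i g(\psi,\chi_i)=g(\psi,\chi_1\cdots\chi_n)\,j(\bchi)$;
\item the Davenport-Hasse multiplication formula
\[
\chi^n(n^{\frac{q-1}{d}})\,j(\underbrace{\chi,\dots,\chi}_{n})=\prod_{\nu^n=1,\ \nu\ne1}j(\chi,\nu)\qquad(n\mid d,\ \chi^n\neq1).
\]
\end{itemize}
Yamamoto \cite{Yamamoto} found relations which do not follow from the classical ones, and their motivic counterparts are posed as a problem at the end of \cite{OT}. Moreover, the motives \eqref{eq:basic} already exist with coefficients in $\Z[\zeta_{pd},1/pd]$, so one may ask which denominators the isomorphisms require. In this paper we lift all the relations, and show that over $\ol\kappa$ no further primes other than $2$ and $3$ need to be inverted.

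Let $\Chow(k,\Lambda)$ be the category of Chow motives over a field $k$ with coefficients in a ring $\Lambda$. We take $h$ to be contravariant, which is opposite to the convention of \cite{OT}; this does not affect the existence of isomorphisms. By a \emph{Gauss-Jacobi motive} we mean a Tate twist of a tensor product of motives \eqref{eq:basic}. We write $\alpha(M)\in\Q(\zeta_{pd})$ for the Frobenius eigenvalue of such a motive $M$.

\begin{thm}\label{thm1}
Let $\Lambda\subset\C$ be a ring with trivial Picard group containing $\Z[\zeta_{pd},1/6pd]$. Let $M$ and $M'$ be Gauss-Jacobi motives.
\begin{enumerate}
\item[(i)] We have $M\simeq M'$ in $\Chow(\ol\kappa,\Lambda)$ if and only if $\alpha(M)/\alpha(M')$ is a root of unity.
\item[(ii)] If $\Lambda$ is a field, then $M\simeq M'$ in $\Chow(\kappa,\Lambda)$ if and only if $\alpha(M)=\alpha(M')$.
\end{enumerate}
\end{thm}

For instance, $\Lambda$ can be the ring of all algebraic integers with $6pd$ inverted. Over $\Z[\zeta_{pd},1/6pd]$ itself, (i) holds up to tensoring with an invertible module. Part (ii) contains \cite[Theorem 1.1]{OT}.

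The theorem rests on the following results on algebraic cycles. A \emph{Tate class} on a variety over $\ol\kappa$ means an element of $H^{2r}(-,\Z_\ell(r))$ fixed by a power of Frobenius.

\begin{thm}\label{thm2}\
\begin{enumerate}
\item[(i)] On a product of complex Fermat varieties of degree $d$ and of arbitrary dimensions, every integral Hodge class is a $\Z[1/6d]$-linear combination of cycle classes.
\item[(ii)] Let $\ell\nmid6pd$. On a product over $\ol\kappa$ of varieties $F_d^{(n)}$ and $A_d$, every Tate class is a $\Z_\ell$-linear combination of cycle classes.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm3}\
\begin{enumerate}
\item[(i)] Let $B$ be a product of complex abelian varieties $B_i$, each having complex multiplication by the ring of integers of a CM field of degree $2\dim B_i$. Let $D$ be the product of the discriminants of these fields. Then every integral Hodge class on $B$ is a $\Z[1/6D]$-linear combination of cycle classes.
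\item[(ii)] Let $B$ be an abelian variety over $\kappa$, let $D$ be the discriminant of the minimal polynomial of its Frobenius endomorphism, and let $\ell\nmid6pD$. Then every Tate class on $B_{\ol\kappa}$ is a $\Z_\ell$-linear combination of cycle classes.
\end{enumerate}
\end{thm}

With rational coefficients, the Hodge conjecture for Fermat varieties was proved for many degrees in \cite{Shioda,Aoki,MMRV}. It has recently been proved for all CM abelian varieties by OpenAI \cite{OpenAI}. Together with the theorems of Milne \cite{Milne} and Kimura \cite{Kimura}, this yields the rational forms of our three theorems, including Theorem \ref{thm1} (ii). It does not say which primes occur in the denominators, and their control is our contribution. Integral results for particular Fermat varieties are found in \cite{AMV}. Note also that the integral Hodge conjecture is false for abelian varieties in general \cite{EGS}.

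We do not use the theorem of \cite{OpenAI}, but we take from that paper the idea of realizing a relation among four CM types by a product of four theta one-forms on a compact ball quotient. The reduction to such relations is due to Hazama \cite{Hazama}, and the one-forms go back to Shimura \cite{Shimura}. In \cite{OpenAI} the integral of the product is shown to be non-zero by archimedean approximation. We need it to be an $\ell$-adic unit. To this end we compare it with a CM value of a Kudla-Millson generating series, and move the CM point in its Hecke orbit modulo $\ell$, as Hida \cite{Hida} did for Hecke $L$-values at ordinary points. Our points are usually not ordinary and their orbits are not dense. We overcome this by combining the Hecke orbit theorem of D'Addezio and van Hoften \cite{DvH} with the fact that the weight is smaller than $\ell-1$.

The best possible statement would give isomorphisms over $\kappa$ itself with only $pd$ inverted. We do not prove this: the primes $2$ and $3$, and the descent of the integral isomorphisms to $\kappa$, remain open (see Remarks \ref{rmk:3} and \ref{rmk:descent}).

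Section 2 collects facts on motives of rank one and on CM periods. In section 3 we prove the integrality of theta one-forms. Section 4 contains the non-vanishing theorem, which is applied in section 5 to produce a unit period. The three theorems are deduced in section 6.

\section{Preliminaries on motives and periods}

\subsection{Coefficients}
Throughout, $\ell\ge5$ is a prime, $\Zb$ is the ring of Witt vectors of $\ol\F_\ell$, and $R$ is the integral closure of $\Z_{(\ell)}$ in $\C$. Identify an algebraic closure of $\Zb[1/\ell]$ with $\C$, and let $O\subset\C$ be its valuation ring and $v$ its valuation. Since $\pi$ is transcendental, we can do this so that $\pi\in O^*$ and so that $v$ induces any prescribed place of $\ol\Q$ above $\ell$. We always assume $\pi\in O^*$, which allows us to ignore powers of $2\pi\ii$. The complex conjugate of $O$ is a ring of the same kind. Note that $O$ contains $R$ and is faithfully flat over $\Z_{(\ell)}$ and $\Z_\ell$.

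We write $H^*(X,O)$ for Betti or $\ell$-adic cohomology with scalars extended to $O$. A class is \emph{algebraic} if it is an $O$-linear combination of cycle classes.

\subsection{Motives of rank one}
Let $k$ be an algebraically closed field of characteristic different from $\ell$. An object of $\Chow(k,O)$ is \emph{elementary} if it is a direct factor of the motive of a curve and its cohomology is of rank one and in degree one. A \emph{monomial} is a Tate twist of a tensor product of elementary motives.

\begin{lem}\label{lem:inv}
Monomials are invertible, and so have endomorphism ring $O$. Two monomials are isomorphic if there are morphisms in both directions which are bijective on cohomology.
\end{lem}

\begin{proof}
Let $N$ be an elementary factor of $h(C)$. The trace of its identity is $-1$, so $N\ot N^\vee(-1)\simeq O(-1)\oplus T$, where $T=(C^2,e)$ has no cohomology. By Kimura's nilpotence theorem \cite{Kimura}, $e$ vanishes with coefficients in $\C$. Hence $e\in\CH^2(C^4)\{\ell\}\ot O$. Bloch's map $\CH^2(C^4)\{\ell\}\to H^3(C^4,\Q_\ell/\Z_\ell(2))$ commutes with correspondences and is injective \cite{Bloch,CTSS}. The correspondence ${}^te\times e$ fixes $e$ and kills the cohomology of $C^4$, which is torsion free. Thus $e=0$. For the last assertion, both composites are units of $O$.
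\end{proof}

\begin{lem}\label{lem:fermat}
Let $X$ be as in Theorem \ref{thm2} (i) with $\ell\nmid d$, or as in Theorem \ref{thm2} (ii). Then every direct factor of $h(X)$ is a direct sum of monomials whose elementary factors are of the form $h(F_d^{(2)})^{\bchi}$ or $h(A_d)^{(\psi,\chi)}$.
\end{lem}

\begin{proof}
Such direct sums are closed under tensor products. They are closed under direct factors by Lemma \ref{lem:inv} and the Krull-Schmidt theorem. They include $h(A_d)$ and $h(F_d^{(2)})$, since the non-zero eigenspaces in $H^1$ of these curves have rank one. By Shioda and Katsura \cite{SK} (see \cite[\S4.2]{OT}), the blow-up of $F_d^{(n)}\times F_d^{(2)}$ along $d$ copies of $F_d^{(n-1)}$ maps onto $F_d^{(n+1)}$ with degree $d\in O^*$. So $h(F_d^{(n+1)})$ is a direct factor of $h(F_d^{(n)})\ot h(F_d^{(2)})\oplus h(F_d^{(n-1)})(-1)^{\oplus d}$, and we conclude by induction.
\end{proof}

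\subsection{CM types}\label{ss:cm}
Let $E\subset\C$ be a Galois CM field unramified at $\ell$. Denote by $E^+$ its maximal real subfield, by $G$ its Galois group and by $\iota\in G$ the complex conjugation. Put $\fo=\sO_E\ot\Z_{(\ell)}$, a principal ideal domain. We assume that $E$ contains an imaginary quadratic field $K$ in which $\ell$ splits, and that the residue degree $f$ of $\ell$ in $E$ is at least $3$. Both conditions are achieved by enlarging $E$.

Put $\Sigma=\mathrm{Gal}(E/K)$. For $a\subset\Sigma$, put $\ol a=\Sigma\setminus a$ and $\Phi(a)=a\cup\iota\ol a$. Every CM type of $E$ is of this form, and $\Phi(\ol a)$ is the conjugate type of $\Phi(a)$. For a CM type $\Psi$, let $B_\Psi$ be an abelian variety of type $\Psi$ with multiplication by $\sO_E$. It is defined over $\ol\Q$ and extends to an abelian scheme over $\Zb$.

Let $X$ be a smooth projective complex variety, and let $\mathrm{Aut}(\C)$ act on the coefficients of $H^*(X,\C)$. We say that $x\in H^1(X,\C)$ has \emph{type $\Psi$} if $\sigma x\in H^{1,0}$ whenever $\sigma|_E\in\Psi$, and $\sigma x\in H^{0,1}$ otherwise. The $1$-eigenline of $E$ in $H^1(B_\Psi,\C)$ has type $\Psi$. The span of the conjugates of a class is defined over $\Q$. Hence the Lefschetz $(1,1)$-theorem shows that the product of two classes in $H^1(X,O)$ of conjugate types is algebraic.

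For $\tau\in G$, write a generator of the $\tau$-part of $H^1_{\mathrm{dR}}(B_\Psi/O)$ as $P(\Psi,\tau)$ times a generator of the $\tau$-part of $H^1(B_\Psi,O)$. Put
\[
\Omega_\Psi=\prod_{\tau\in\Psi}P(\Psi,\tau).
\]
These numbers are defined up to $O^*$. We identify a subset of $G$ with the sum of its elements in $\Z[G]$.

\begin{lem}\label{lem:period}
There is a function $b\colon G\to\Q$ with $b(\iota\sigma)=-b(\sigma)$ such that $v(P(\Psi,\tau))=\beta(\Psi,\tau)$, where $\beta$ is the bilinear form on $\Z[G]$ given by $\beta(\sigma,\tau)=b(\sigma\tau^{-1})$.
\end{lem}

\begin{proof}
Twisting the action of $E$ gives $P(\Psi,\tau)=P(\Psi\tau^{-1},1)$. So it suffices to show that $\sum n_j\Psi_j=rG$ implies $\sum n_jv(P(\Psi_j,1))=0$. Under this hypothesis, the tensor product over $\fo$ of the modules $H^1(B_{\Psi_j},\Z_{(\ell)})^{\ot n_j}$ is generated over $\fo$ by a Hodge class. By the theorem of Blasius and Wintenberger \cite{Blasius}, the $\ell$-adic and de Rham components of a Hodge class correspond under the $\ell$-adic comparison isomorphism. By \cite[Theorems 1.2.1, 1.4.2]{Kisin}, there is an additive tensor functor from lattices in crystalline representations to lattices in their de Rham modules, which takes $H^1(B,\Z_\ell)$ to $H^1_{\mathrm{dR}}$ of the abelian scheme $B$. It respects tensor products over the \'etale algebra $\fo\ot\Z_\ell$, as these are direct summands of tensor products over $\Z_\ell$. Therefore our Hodge class also generates the tensor product of the de Rham lattices over $\fo\ot O$. Taking $1$-components gives the claim.
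\end{proof}

\begin{lem}\label{lem:dRB}
Let $\mathcal S$ be a smooth projective surface over $\Zb$ with geometrically connected fibres, and put $S=\mathcal S_\C$. Let $\Psi$ be a CM type containing $1$. If the class of $\eta\in H^0(\mathcal S_O,\Omega^1)$ has type $\Psi$, then it lies in $P(\Psi,1)H^1(S,O)$.
\end{lem}

\begin{proof}
Let $w$ generate the $1$-part of the invariant differentials of $B=B_\Psi$ over $\Zb$. Take $f_1,\dots,f_r\in\Hom(\Alb S,B)$ which form an $\fo$-basis after localization at $\ell$. Consider the linear map $H^1(B,\C)\to H^1(S,\C)$ sending $w$ to $\eta$ and the other eigenlines to zero. All its conjugates preserve Hodge types, so it is a complex combination of morphisms of Hodge structures. Thus $\eta=\sum c_if_i^*w$ with $c_i\in\C$, and we have to show $c_i\in O$.

Let $\mathcal C\subset\mathcal S$ be a hyperplane section smooth over $\Zb$, with Jacobian $J$. The $f_i$ define an $\sO_E$-linear homomorphism $u\colon J\ot_\Z\sO_E\to B^r$. It is defined over $\Zb$ because both sides have good reduction. We claim that $u$ is surjective on $\ell$-adic Tate modules. Otherwise there are a prime $\mathfrak P\mid\ell$ and $e_i\in\sO_E$, not all in $\mathfrak P$, such that $f_0=\sum e_if_i$ maps $T_\ell J$ into $\mathfrak PT_\ell B$. As $T_\ell J\to T_\ell\Alb S$ is onto, $ef_0$ is then divisible by $\ell$ for any $e\in\ell\mathfrak P^{-1}\setminus\mathfrak P$. This contradicts the choice of the $f_i$.

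So $u$ is surjective, and the component group of its generic kernel has order prime to $\ell$. Over a base of absolute ramification index less than $\ell-1$, an exact sequence of abelian varieties with good reduction extends to an exact sequence of abelian schemes \cite[7.5, Theorem 4]{BLR}. Hence $u$ is smooth, and $u^*$ is injective on invariant differentials modulo $\ell$. On the $1$-parts, this says that the forms $f_i^*w|_{\mathcal C}$ are linearly independent modulo $\ell$. Since $\eta|_{\mathcal C}$ is integral, $c_i\in O$.
\end{proof}

\section{Theta one-forms}

\subsection{Integral theta series}\label{ss:theta}
Let $L$ be a free $\Z_{(\ell)}$-module of rank $2n$ with a perfect alternating form. Let $\sS(L)$ be the Schr\"odinger representation of its adelic Heisenberg group, and $\Theta$ the theta functional. A symplectic basis of $L$ identifies $\sS(L)$ with the Schwartz space of $\A^n$, and $\Theta$ with summation over $\Q^n$. The models for two bases are identified by the intertwiner preserving $\Theta$. Let $\sS_f$ be the module of $R$-valued Schwartz functions on $\A_f^n$ of the form $1_{\Z_\ell^n}\ot\varphi^\ell$.

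Let $J$ be a positive complex structure on $L_\R$, with period matrix $\Pi$ and normalized differentials $du_1,\dots,du_n$. Its \emph{Gaussian} is $\phi_J(x)=\exp(\pi\ii\,{}^tx\Pi x)$. Given a non-zero holomorphic $n$-form $\lambda=\Delta\,du_1\wedge\dots\wedge du_n$, put
\[
\sM(L,J,\lambda)=\Delta^{-1/2}\phi_J\ot\sS_f\ \subset\sS(L).
\]
An element $g$ of the real metaplectic group takes the vector $\Delta^{-1/2}\phi_J$ attached to $(J,\lambda)$ to the one attached to $(gJ,g\lambda)$, up to sign. The $\Theta$-preserving operator of $\gamma\in\Sp(L)$ factors as $\gamma_\infty\ot\gamma_f$ with $\gamma_\infty$ metaplectic.

\begin{lem}\label{lem:weil}
The module $\sM(L,J,\lambda)$ does not depend on the symplectic basis. Equivalently, $\gamma_f$ preserves $\sS_f$ for all $\gamma\in\Sp(L)$. In particular, $\sM$ takes orthogonal sums to tensor products.
\end{lem}

\begin{proof}
The group $\Sp_{2n}(\Z_{(\ell)})$ is generated by $\GL_n(\Z_{(\ell)})$, the upper unipotent matrices and the Weyl element. The first act by substitutions, and change $\Delta$ by a unit. The second multiply the values of a function in $\sS_f$ by roots of unity. The Weyl element acts by the Fourier transform. This preserves $\sS_f$, because the relevant volumes are prime to $\ell$. It multiplies the Gaussian by $\det(\Pi/\ii)^{-1/2}$, which matches the change of $\Delta^{-1/2}$ up to a root of unity.
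\end{proof}

Let $\rho$ be the action of $L_\C$ through the Heisenberg Lie algebra at infinity. The $(-\ii)$-eigenspace of $J$ kills $\phi_J$. A vector $y$ of the $\ii$-eigenspace $\Lie=\C^n$ multiplies $\phi_J$ by $2\pi\ii\,{}^txy$, and we call $\rho(y)$ a \emph{creation operator}. A homogeneous polynomial in creation operators takes $\phi_J$ to $Q\phi_J$, where $Q$ is a polynomial whose leading term is the same expression in these linear forms. Thus such a $Q$ is determined by its leading term.

Suppose that $(L,J)$ is the homology of a product of varieties $B_\Psi$. Then $L\ot R$ is a sum of eigenlines, which gives \emph{Betti lattices} over $R$ in $\Lie$ and its dual. In this case we always take a Betti generator for $\lambda$, and write $\sM(L,J)$.

\subsection{One-forms on ball quotients}
Choose $\delta\in\sO_{E^+}$ prime to $\ell$, negative at the identity embedding and positive at the others. Give $V=\fo e_1\oplus\fo e_2\oplus\fo e_3$ the hermitian form $\mathrm{diag}(1,1,\delta)$. Let $\B$ be the ball of negative lines $s=\C(t_1,t_2,1)$ in $V_1=V\ot_\fo\C$, with origin $s_0$. We regard $\SU(V)$ as a group over $\Q$. Let $\Gamma(N)$ consist of its rational elements with entries in $\sO_E$ which are congruent to $1$ modulo $N$. We call $\Gamma$ \emph{good} if $\Gamma(N')\subset\Gamma\subset\Gamma(N)$ for some $N,N'\ge3$ prime to $\ell$. Then $S_\Gamma=\Gamma\backslash\B$ is a smooth projective surface, since $E^+\ne\Q$.

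Let $W$ be a free $\fo$-module of rank one with a perfect skew-hermitian form. Its \emph{type} is the CM type $\Phi$ whose complex structure on $W_\R$ is positive for the trace of the form. Every type occurs, by weak approximation. Put $L=V\ot_\fo W$, with the trace of the product form. For $s\in\B$, let $J_s$ be the complex structure on $L_\R$ induced from $W$, with its sign changed on the line $s$. It is positive. The pair $(L,J_{s_0})$ is the homology of $B_\Phi^2\times B_{\Phi'}$, where $\Phi'$ is obtained from $\Phi$ by exchanging $1$ and $\iota$. Put $\sM_W=\sM(L,J_{s_0})$.

The Weil representation gives an action of $\SU(V)(\A)$ on $\sS(L)$ under which rational elements preserve $\Theta$ \cite[\S3]{GR}. It is unique, because the local groups have no non-trivial characters. Suppose $1\in\Phi$. Identify $L$ with $V$ by a generator of $W$, and let $y_j\in L\ot R$ be the $1$-eigencomponent of $e_j$. For $m\in\sM_W$, define a one-form $\eta(m)$ on $\B$ by
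\begin{equation}\label{eq:eta}
(g^*\eta(m))_{s_0}=\sum_{j=1}^2\Theta(g\,\rho(y_j)m)\,dt_j\qquad(g\in\SU(V)(\R)).
\end{equation}
If $\iota\in\Phi$, we use the $\iota$-eigencomponents and $d\ol t_j$ instead. The forms so obtained are the complex conjugates of those attached to $W$ with the opposite form.

Here is the classical description of \eqref{eq:eta} for $1\in\Phi$. The $J_s$ define a holomorphic family of abelian varieties. Its Hodge bundle $\omega$ has $1$-part $\omega^+=(V_1/s)^\vee$ and $\iota$-part $\omega^-=s$, and the other parts are constant. There are $\SU(V)(\R)$-equivariant isomorphisms
\begin{equation}\label{eq:KS}
\det\omega\simeq(\omega^-)^{\ot2},\qquad\omega^-\ot\omega^+\simeq\Omega^1_\B.
\end{equation}
We normalize them at $s_0$ by the Betti lattices and by $dt_1,dt_2$. The second is then the Kodaira-Spencer isomorphism up to $O^*$. For $m=\Delta^{-1/2}\phi_{J_{s_0}}\ot\varphi$, the gradient of the theta function,
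\[
\vartheta_\varphi=(du_1\wedge\dots\wedge du_n)^{1/2}\ot\sum_{x\in\Q^n}\varphi(x)\exp(\pi\ii\,{}^tx\Pi x)\,2\pi\ii\,{}^tx\,du,
\]
is a section of $(\det\omega)^{1/2}\ot\omega$. By the formulas of subsection \ref{ss:theta}, $\eta(m)$ is the image under \eqref{eq:KS} of its projection to $(\det\omega)^{1/2}\ot\omega^+$. In particular $\eta(m)$ is well defined and holomorphic. We have $\gamma^*\eta(m)=\eta(\gamma_f^{-1}m)$ for $\gamma\in\Gamma(1)$.

\begin{ppn}\label{ppn:theta}
Let $W$ have type $\Phi$, and let $m\in\sM_W$ be fixed by a good group $\Gamma$. Then the class of $\eta(m)$ on $S_\Gamma$ has type $\Phi^{-1}$ and lies in $\Omega_\Phi^{3/2}H^1(S_\Gamma,O)$.
\end{ppn}

\begin{proof}
Complex conjugation takes $B_\Phi$ and its periods, formed with the conjugate of $O$, to those of the conjugate type, formed with $O$. So we may assume $1\in\Phi$.

The type is given by a theorem of Liu \cite[Proposition 4.13, Theorem 4.18]{Liu21}; see \cite{OpenAI} for another approach. Let $\mu$ be a conjugate symplectic Hecke character of $E$ of weight one, with CM type $\Phi_\mu$. Consider the part of $H^1$ of the Shimura variety of $\UU(V)$ which belongs to the theta lifts from $\UU(1)$ with splitting character $\mu$. The theorem says that it is spanned by pull-backs of one eigenvector in $H^1$ of a CM abelian variety of the reflex type. Thus its classes all have type $\Phi_\mu^{-1}$, or all have the conjugate type, according to sign conventions. Now the double cover of the stabilizer of $s_0$ in $\UU(V)(\R)$ acts on $\sum_j\rho(y_j)\phi_{J_{s_0}}\,dt_j$ by $\prod_{\tau\in\Phi}\tau(\det)^{1/2}$. This character is cancelled by a splitting character $\mu$ of weight one whose type is $\Phi$ up to conjugation. With this $\mu$, formula \eqref{eq:eta} extends to $\UU(V)(\A)$, and decomposing under the centre writes $\eta(m)$ as a finite sum of such lifts. So its type is $\Phi^{-1}$ or the conjugate one. As $\eta(m)$ is holomorphic and $1\in\Phi^{-1}$, it is the former.

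We turn to integrality. Let $N'$ be prime to $\ell$ and sufficiently divisible. Then $S_{\Gamma(N')}$ is a component of a PEL moduli space, and has a smooth projective model over $\Zb$ with geometrically connected fibres, on which the Kodaira-Spencer map is an isomorphism \cite{Lan}. Its quotient by the free action of $\Gamma/\Gamma(N')$ is a model $\mathcal S$ of $S_\Gamma$ of the same kind. The integrality of a one-form on $\mathcal S$ can be checked on this \'etale cover.

The square $\vartheta_\varphi^{\ot2}$ is a vector-valued Siegel modular form of level prime to $\ell$ with Fourier coefficients in $O$. It is integral by the $q$-expansion principle \cite{FC}, and so is its pull-back to our model. The line bundle $\det\omega\ot(\omega^-)^{-2}$ is trivial on the generic fibre, hence on the model. Therefore the first isomorphism of \eqref{eq:KS} is a constant times an integral isomorphism. Comparing Betti and de Rham generators at $s_0$, we find that the constant is $\Omega_\Phi^2\Omega_{\Phi'}P(\Phi',\iota)^{-2}$. Hence
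\[
\eta(m)\in\Omega_\Phi\,\Omega_{\Phi'}^{1/2}P(\Phi',\iota)^{-1}H^0(\mathcal S_O,\Omega^1).
\]
By Lemmas \ref{lem:dRB} and \ref{lem:period}, the class of $\eta(m)$ is an integral class times a constant of valuation
\[
\beta(\Phi,\Phi)+\tfrac12\beta(\Phi',\Phi')-\beta(\Phi',\iota)+\beta(\Phi^{-1},1).
\]
The form $\beta$ is odd in each variable, and $\Phi'=\Phi-1+\iota$. So the last three terms are, respectively,
\[
\tfrac12\beta(\Phi,\Phi)-\beta(\Phi,1)-\beta(1,\Phi)+2\beta(1,1),\qquad
\beta(\Phi,1)-2\beta(1,1),\qquad\beta(1,\Phi).
\]
The total is $\frac32\beta(\Phi,\Phi)=\frac32v(\Omega_\Phi)$.
\end{proof}

\section{Modular forms of weight three modulo $\ell$}

Let $\fl$ be the prime of $K$ below the maximal ideal of $O$. Identify $\Sigma$ with $\Hom(\sO_{E^+},\ol\F_\ell)$. Frobenius permutes this set in cycles of length $f\ge3$, and we write it as $j\mapsto j+1$. For $a\subset\Sigma$, let $X_a$ be the special fibre of $B_{\Phi(a)}[\fl^\infty]$. It is the unique $\ell$-divisible group over $\ol\F_\ell$ of rank one over $\sO_{E^+}\ot\Z_\ell$ whose Lie algebra has type $a$. We write $i$ for the subset $\{i\}$, and $\ol i$ for its complement.

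\subsection{Hilbert modular forms}
Let $\mathcal H$ be a Hilbert modular variety over $\ol\F_\ell$ for $E^+$, of principal level at least $4$ and prime to $\ell$. Let $\omega_j$ $(j\in\Sigma)$ be its Hodge line bundles, and $\Ha_j\in H^0(\omega_{j-1}^\ell\ot\omega_j^{-1})$ the partial Hasse invariants, with divisors $Z_j$. We use three facts, all found in \cite{DK}.
\begin{enumerate}
\item[(a)] The $Z_j$ are smooth and meet transversally \cite{GO}.
\item[(b)] Each $Z_j$ is a $\PP^1$-bundle. On a fibre, $\omega_j$ has degree $\ell$, $\omega_{j-1}$ has degree $-1$, and the other Hodge line bundles have degree $0$ \cite{TX}.
\item[(c)] A non-zero Hilbert modular form is divisible by a largest monomial in the $\Ha_j$, and all the weights of the quotient are non-negative \cite[Corollary 1.2]{DK}.
\end{enumerate}

\begin{lem}\label{lem:hilbert}
Let $i\in\Sigma$. If a form $\mathsf f$ of parallel weight $3$ on $\mathcal H$ vanishes at every point whose $\ell$-divisible group is isomorphic to $X_i\oplus X_{\ol i}$, then $\mathsf f=0$.
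\end{lem}

\begin{proof}
We first show that a point lying on $Z_i$ and $Z_{i+1}$ and on no other $Z_j$ has this $\ell$-divisible group. On the cycles not containing $i$, the group is ordinary, as required. On the cycle of $i$, let $\bigoplus_{j\in\Z/f}D_j$ be the Dieudonn\'e module, with Verschiebung $\mathsf V$. Then $\omega_j=\mathsf VD_{j+1}/\ell D_j$, and $\Ha_j=0$ if and only if $\mathsf V^2D_{j+1}=\ell D_{j-1}$. So the lattices $\mathsf V^jD_j$ $(j\in\Z)$ form a path in the tree of $D_0[1/\ell]$ which turns back exactly at $j\equiv i,i+1\bmod f$. Since $f\ge3$, the path runs along a doubly infinite geodesic, and all its steps have the same direction except those from $j$ to $j+1$ with $j\equiv i$. The two ends of the geodesic are lines stable under $\mathsf V^f$ which split all these lattices. They decompose the Dieudonn\'e module into two summands of rank one. One of them contains $\omega_i$ and the other contains the remaining $\omega_j$, as claimed.

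By (a), it follows that $\mathsf f|_{Z_i}$ is divisible by $\Ha_{i+1}$. By (b), the quotient is a section of a line bundle of degree $3(\ell-1)-\ell^2<0$ on each fibre. Hence $\Ha_i$ divides $\mathsf f$. Suppose $\mathsf f\neq0$, and let $\prod\Ha_j^{m_j}$ be the monomial in (c). Then $3+m_j-\ell m_{j+1}\ge0$ for all $j$. If $m_{j+1}$ is the largest exponent, we get $(\ell-1)m_{j+1}\le3$. This is impossible, since $m_{j+1}\ge m_i\ge1$ and $\ell\ge5$.
\end{proof}

\begin{rmk}\label{rmk:3}
The lemma is false for $\ell=3$, as one sees by multiplying a form of weight one by the Hasse invariant. This is the reason for inverting $3$. The prime $2$ is also excluded in Lemmas \ref{lem:dRB} and \ref{lem:weil}.
\end{rmk}

\subsection{Hermitian modular forms}
Let $W$ be the split perfect skew-hermitian $\fo$-module of rank four. Let $\Sh$ be the special fibre over $\ol\F_\ell$ of the PEL Shimura variety for $\mathrm{Res}_{K/\Q}\mathbb G_m\times\UU(W)$, at a sufficiently small level which is hyperspecial at $\ell$ (cf.\ \cite{RSZ}). It classifies pairs $(B_0,B)$ with prime-to-$\ell$ polarizations and level structure. Here $B_0$ is an elliptic curve with multiplication by $\sO_K$, and $B$ has an action of $\fo$ of signature $(2,2)$ at every place. Let $\sL$ be the determinant of the $\Sigma$-part of the Hodge bundle of $B$.

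The $\ell$-divisible group of $(B_0,B)$ with its structures is determined by the $\sO_{E^+}$-module $B[\fl^\infty]$. Let $a_1,\dots,a_4$ be subsets of $\Sigma$ which cover each element exactly twice. The points with $B[\fl^\infty]\simeq\bigoplus X_{a_k}$ form a central leaf $C(a_1,\dots,a_4)$. By D'Addezio and van Hoften \cite[Theorem 1]{DvH}, whose theorem includes the discrete part due to Kret and Shin, \emph{the prime-to-$\ell$ Hecke orbit of any closed point of a central leaf is Zariski dense in the leaf}. Their hypotheses hold here: the datum is of Hodge type, its adjoint group is $\Q$-simple, and $\ell$ is odd.

\begin{thm}\label{thm:nonvan}
Let $\mathsf f\in H^0(\Sh,\sL^3)$ be non-zero. Then $\mathsf f$ does not vanish identically on the Hecke orbit of any point of the leaves attached to the quadruples
\begin{equation}\label{eq:quad}
(a,\ol a,\emptyset,\Sigma),\qquad(a\cup i,\emptyset,\ol a,\ol i),\qquad(\ol{a\cup i},\Sigma,a,i),
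\end{equation}
where $a\subset\Sigma$ and, in the last two, $i\in\ol a$.
\end{thm}

\begin{proof}
Call an unordered quadruple \emph{null} if $\mathsf f$ vanishes on its leaf. By the density theorem, it suffices to show that the quadruples \eqref{eq:quad} are not null. We prove two implications.

(1) \emph{If $(a\cup a',a\cap a',a_3,a_4)$ is null, so is $(a,a',a_3,a_4)$.} The deformation space of $X_a\oplus X_{a'}$ with its $\sO_{E^+}$-action is the completion of a unitary PEL Shimura variety at the reduction of $B_{\Phi(a)}\times B_{\Phi(a')}$. The $\mu$-ordinary locus is dense \cite{Wedhorn}, and a $\mu$-ordinary group over an algebraically closed field is the direct sum of groups of rank one with nested types \cite[\S1]{Moonen}. So the geometric generic fibre of the universal deformation is $X_{a\cup a'}\oplus X_{a\cap a'}$. Add the constant deformation of $X_{a_3}\oplus X_{a_4}$. By the Serre-Tate theorem, every point of the second leaf is a specialization of a point of the first.

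(2) \emph{If $(a,\ol a,i,\ol i)$ is null, so is $(a,\ol a,\emptyset,\Sigma)$.} Fix $B_0$. For Hilbert modular varieties of sufficiently deep level, the rule
\[
B'\mapsto\bigl(B_0,(B_{\Phi(a)}\times B')\ot_\Z\sO_K\bigr)
\]
defines compatible morphisms to the members of the prime-to-$\ell$ tower above $\Sh$. Here only the action of $\sO_{E^+}$ on $B_{\Phi(a)}$ is retained. The $\fl$-divisible group of the image is $X_a\oplus X_{\ol a}\oplus B'[\ell^\infty]$, and $\sL$ pulls back to $\bigotimes_j\omega_j$. Every Hecke translate of $\mathsf f$ vanishes above $C(a,\ol a,i,\ol i)$, so its pull-back is zero by Lemma \ref{lem:hilbert}. Taking $B'$ ordinary, we see that $\mathsf f$ vanishes on a Hecke orbit in $C(a,\ol a,\emptyset,\Sigma)$. The density theorem gives (2).

Now we use induction on $|a|$. The leaf of $(\emptyset,\Sigma,\emptyset,\Sigma)$ is the ordinary locus, which is dense, so it is not null. Suppose that $(a,\ol a,\emptyset,\Sigma)$ is not null and $i\in\ol a$. By (2), $(a,i,\ol a,\ol i)$ is not null. Apply (1) to its first pair, to its second pair, and to both. This shows that the last two quadruples in \eqref{eq:quad} and $(a\cup i,\ol{a\cup i},\emptyset,\Sigma)$ are not null.
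\end{proof}

\section{A unit period}

\begin{thm}\label{thm:unit}
For each quadruple $(a_1,\dots,a_4)$ in \eqref{eq:quad}, there are a smooth projective complex surface $S$ and classes $x_k\in H^1(S,O)$ of type $\Phi(a_k)$ such that $\int_Sx_1x_2x_3x_4\in O^*$.
\end{thm}

The list \eqref{eq:quad} is stable under inversion in the group $\Sigma$, and $\Phi(a)^{-1}=\Phi(a^{-1})$. So we put $\Phi_k=\Phi(a_k)$ and look for classes of type $\Phi_k^{-1}$.

\subsection{The CM point}
Choose $W_1,W_2$ of rank one and of types $\Phi_1,\Phi_2$, and give $W_1\oplus W_2$ the opposite form. Since $\sum\Phi_k=2G$, weak approximation provides a perfect line $W_3$ of type $\Phi_3$ in it, and the orthogonal complement $W_4$ has type $\Phi_4$. Then $W=W_1\oplus\dots\oplus W_4$ is split.

Choose a Lagrangian direct summand $U\subset W$ whose six Pl\"ucker coordinates with respect to the $W_k$ lie in $\fo^*$. This is possible by weak approximation in $\UU(W)$. Indeed, at each prime of $E^+$ above $\ell$ this group is $\GL_4$, the Lagrangians are arbitrary planes, and the projective line over the residue field has at least four points. Choose also a Lagrangian complement $U'$ and dual bases of $U,U'$.

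The symmetric domain of $\UU(W)$ now becomes a product of Hermitian half-spaces with variable $Z=(Z_\tau)_{\tau\in\Sigma}$, the period matrices $(Z_\tau,1)$ being normalized on $U$. The complex structures of the $W_k$ define a point $Z^0$, at which the abelian variety is $\prod B_{\Phi_k}$ up to prime-to-$\ell$ isogeny. By the choice of $U$, the module $U\ot R$ projects isomorphically onto the Betti lattices of both eigenspaces of the complex structure. Consequently the normalized differentials at $Z^0$ form a Betti basis, and
\begin{equation}\label{eq:ImZ}
\operatorname{Im}Z^0_\tau:=(Z^0_\tau-{}^t\ol{Z^0_\tau})/2\ii\ \in\GL_2(R).
\end{equation}

Put $L_k=V\ot W_k$ and $L=V\ot W$. On $L$ we use a symplectic basis adapted to $V\ot U$ and $V\ot U'$, so that $\sS(L)$ is the Schwartz space of $V_\A^2$. By uniqueness, the linear action of $\SU(V)(\A)$ on this space is the tensor product of its actions on the $\sS(L_k)$. Let $\phi_Z$ be the Gaussian of the complex structure given by $(s_0,Z)$. For $Z=Z^0$ the number $\Delta$ is a unit, again by the choice of $U$. So Lemma \ref{lem:weil} gives
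\begin{equation}\label{eq:tensor}
\phi_{Z^0}\ot\sS_f=\sM_{W_1}\ot_R\dots\ot_R\sM_{W_4}.
\end{equation}
We extend $\eta$ to this module by $\eta(m_1\ot\dots\ot m_4)=\eta(m_1)\wedge\dots\wedge\eta(m_4)$.

Fix a symplectic basis of each $L_k$, with $\Z$-span $L_k^0$. Let $\epsilon_0\in\sM_{W_k}$ be the vector whose finite part is the characteristic function of the integral points. For $y\in L_k$, let $\epsilon_y$ be its translate by $y$ in the finite Heisenberg group. Changing $y$ modulo $L_k^0$ multiplies $\epsilon_y$ by a root of unity of order prime to $\ell$. By finite Fourier inversion, the $\epsilon_y$ for $y\in L_k/L_k^0$ form an $R$-basis of $\sM_{W_k}$. They correspond to theta functions with characteristics.

Choose $N\ge3$ prime to $\ell$ such that $\Gamma=\Gamma(N)$ preserves $L_k^0$ and fixes $\epsilon_0$ for each $k$. No condition is needed at $\ell$, where the perfect group $\mathrm{SL}_3(\sO_{E^+}\ot\Z_\ell)$ preserves the line of $\epsilon_0$. Then $\gamma_f\epsilon_y=\epsilon_{\gamma y}$ for $\gamma\in\Gamma$.

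\subsection{The Kudla-Millson series}
Let $\varphi\in\sS_f$ be $\Gamma$-invariant. We recall the theta form $\theta(Z,\varphi)$ of Kudla and Millson \cite{KM86,KM90} (see also \cite[\S3]{Liu11}). It is the $(2,2)$-form on $S_\Gamma$ given by
\[
(g^*\theta(Z,\varphi))_{s_0}=\Theta\bigl(g(Q_Z\phi_Z)\ot\varphi\bigr)\,dt_1\wedge dt_2\wedge d\ol t_1\wedge d\ol t_2 .
\]
Here $Q_Z\phi_Z$ is obtained from $\phi_Z$ by a homogeneous polynomial of degree four in creation operators (the product of four Howe operators). Up to a root of unity and powers of $\sqrt2$ and $\pi$, the leading term of $Q_Z$ is
\begin{equation}\label{eq:lead}
\det(\operatorname{Im}Z_1)\,|\det x^+|^2,
\end{equation}
where $x^+$ is the $2\times2$ matrix of the $e_1$- and $e_2$-coordinates of $x\in V_1^2$.

Their theorem says that $\sE_\varphi(Z)=\int_{S_\Gamma}\theta(Z,\varphi)$ is a holomorphic Hermitian modular form of parallel weight $3$, that $\sE_\varphi|\gamma=\sE_{\gamma_f^{-1}\varphi}$ for rational $\gamma\in\SU(W)$, and that
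\[
\sE_\varphi(Z)=\sum_{x\in\Gamma\backslash V_\Q^2}\varphi(x)\deg(x)\exp\Bigl(2\pi\ii\sum_{\tau\in\Sigma}\tr\bigl(\tau(T(x))Z_\tau\bigr)\Bigr).
\]
Here $T(x)$ is the Gram matrix, and $x$ runs over the pairs spanning a totally positive subspace. The integer $\deg(x)$ is the degree of the special cycle of $x$ with respect to the dual tautological bundle. If $x$ has rank two, the cycle is a point and $\deg(x)=1$.

The level of $\sE_\varphi$ is prime to $\ell$. The module of all the $\sE_\varphi$ is stable under $\UU(W)(\Z_{(\ell)})$. For $\SU(W)$ this follows from Lemma \ref{lem:weil}. By Hilbert's theorem 90, the whole group is generated by this subgroup and the Levi subgroup $\GL_2(\fo)$, and the latter acts by substitutions in $\varphi$ and multiplication by units.

\begin{lem}\label{lem:compare}
There is $\varepsilon\in O^*$ such that $\theta(Z^0,\varphi)=\varepsilon\,\eta(\phi_{Z^0}\ot\varphi)$.
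\end{lem}

\begin{proof}
Exactly two of the $\Phi_k$ contain $1$. Let $y_j^{(k)}$ be the vectors used in \eqref{eq:eta} for $W_k$. Then $\eta(\phi_{Z^0}\ot\varphi)$ is given by the same formula as $\theta(Z^0,\varphi)$, with $Q_{Z^0}\phi_{Z^0}$ replaced by
\[
\pm\det\bigl(\rho(y_j^{(k)})\bigr)_{j,\ \Phi_k\ni1}\cdot\det\bigl(\rho(y_j^{(k)})\bigr)_{j,\ \Phi_k\ni\iota}\ \phi_{Z^0}.
\]
Modulo vectors killing $\phi_{Z^0}$, the vectors in the first determinant are $e_j\ot u_k$, where the two $u_k$ form a basis of the $1$-part of $U\ot R$. The same holds for the second determinant and the $\iota$-part. So the leading term is $(2\pi)^4|\det x^+|^2$ times a unit of $R$. By \eqref{eq:ImZ} and \eqref{eq:lead}, the two leading terms differ by a unit of $O$. The two polynomials therefore differ by the same unit.
\end{proof}

\begin{lem}\label{lem:coef}
Some $\sE_{\varphi_0}$ has integral Fourier coefficients, one of which is $1$.
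\end{lem}

\begin{proof}
Let $\varphi_0$ be the characteristic function of the integral pairs congruent to $(e_1,e_2)$ modulo $N$. We show that such pairs $x=(x_1,x_2)$ with $T(x)=1$ form one $\Gamma$-orbit. There is a unique rational $g\in\SU(V)$ with $ge_1=x_1$ and $ge_2=x_2$. The vectors $x_1,x_2$ span an orthogonal summand of $\sO_E^3$, whose complement is $\mathfrak a\,ge_3$ for a fractional ideal $\mathfrak a$. As $\det g=1$, we have $\mathfrak a=\sO_E$, so $g$ is integral. For $j=1,2$ we have $(ge_3,e_j)=(ge_3,e_j-x_j)\equiv0\bmod N$. Using $\det g=1$ again, we get $g\in\Gamma(N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unit}}
By Lemma \ref{lem:coef} and the $q$-expansion principle \cite{Lan,Lan2}, $\sE_{\varphi_0}$ defines an integral section of $\sL^3$ on the neutral component of the Shimura variety, with non-zero reduction. Extend the reduction by zero to a section $\mathsf f$ on $\Sh$. The point $Z^0$ reduces to a point of $C(a_1,\dots,a_4)$. Its prime-to-$\ell$ Hecke translates in the neutral component are the points $\gamma Z^0$ with $\gamma\in\UU(W)(\Z_{(\ell)})$. By Theorem \ref{thm:nonvan}, $\mathsf f$ is non-zero at the reduction of one of them. Write $\sE_{\varphi_0}|\gamma=\sE_\varphi$.

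At $Z^0$, a de Rham generator of $\sL$ is $\Omega=\prod_k\prod_{\tau\in a_k}P(\Phi_k,\tau)$ times the generator given by the normalized differentials. Thus $\sE_\varphi(Z^0)\in\Omega^3O^*$. By Lemma \ref{lem:period},
\[
2v(\Omega)-\sum_kv(\Omega_{\Phi_k})=\sum_k\beta(\Phi_k,a_k-\iota\ol a_k)=\beta(2G,\Sigma)=0.
\]
Put $m=\phi_{Z^0}\ot\varphi$. Lemma \ref{lem:compare} now gives
\begin{equation}\label{eq:unit}
\prod_k\Omega_{\Phi_k}^{-3/2}\int_{S_\Gamma}\eta(m)\in O^*.
\end{equation}

It remains to replace $m$ by a pure tensor. We cannot simply pass to a cover on which all its factors are defined, because the degree could be divisible by $\ell$. Using \eqref{eq:tensor}, write $m=\sum_yc_y\epsilon_y$ with $c_y\in R$, where $y=(y_k)$ runs over representatives of $\prod L_k/L_k^0$ and $\epsilon_y=\bigotimes\epsilon_{y_k}$. The group $\Gamma$ fixes $m$ and permutes the lines $R\epsilon_y$. If $c_y\neq0$, the stabilizer $\Gamma_y$ of the class of $y$ therefore fixes $\epsilon_y$. Unfolding gives
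\[
\int_{S_\Gamma}\eta(m)=\sum_{y\bmod\Gamma}c_y\int_{S_{\Gamma_y}}\eta(\epsilon_y).
\]
The subgroup $\Gamma'_y\subset\Gamma_y$ fixing each $\epsilon_{y_k}$ is good. Its index is prime to $\ell$, since $\Gamma_y$ acts on these vectors by roots of unity of order prime to $\ell$. By Proposition \ref{ppn:theta}, the class $x_k$ of $\Omega_{\Phi_k}^{-3/2}\eta(\epsilon_{y_k})$ lies in $H^1(S_{\Gamma'_y},O)$ and has type $\Phi_k^{-1}$. So the unit \eqref{eq:unit} is an $O$-linear combination of the numbers $\int_{S_{\Gamma'_y}}x_1x_2x_3x_4\in O$. One of them is a unit. \qed

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\subsection{Hodge classes}

\begin{ppn}\label{ppn:hodge}
Let $X$ be a smooth projective complex variety, and let $x_1,\dots,x_{2r}\in H^1(X,O)$ have types $\Psi_1,\dots,\Psi_{2r}$ with $\sum\Psi_j=rG$. Then $x_1\cdots x_{2r}$ is algebraic.
\end{ppn}

\begin{proof}
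Let $a\subset\Sigma$, and apply Theorem \ref{thm:unit} to $(a,\ol a,\emptyset,\Sigma)$. The product of the last two classes is algebraic, hence an $O$-linear combination of classes of smooth connected curves. On one of these curves $C$ we obtain $z_a,z_a'\in H^1(C,O)$, of types $\Phi(a)$ and $\Phi(\ol a)$, with $\int_Cz_az_a'=1$. The class $z'_a\times z_a$ is algebraic. Up to sign it is an idempotent of $\End(h^1(C))=\End(\mathrm{Jac}\,C)\ot O$. Its image is an elementary motive $M_a$ with cohomology $Oz_a$.

If $x\in H^1(Y,O)$ has type $\Phi(a)$, then $z_a'\times x$ is algebraic. It gives a morphism $M_a\to h(Y)$ sending $z_a$ to $\pm x$. Taking $Y=C$ and using the cup product, we get a morphism $M_a\ot M_{\ol a}\to O(-1)$ which is bijective on cohomology. The algebraic class $z_a\times z_{\ol a}$ gives one in the other direction. By Lemma \ref{lem:inv},
\begin{equation}\label{eq:dual}
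M_a\ot M_{\ol a}\simeq O(-1).
\end{equation}
For $i\in\ol a$, the surfaces attached to the other two quadruples in \eqref{eq:quad} likewise give morphisms
\[
M_{a\cup i}\ot M_\emptyset\ot M_{\ol a}\ot M_{\ol i}\to O(-2),\qquad
M_{\ol{a\cup i}}\ot M_\Sigma\ot M_a\ot M_i\to O(-2)
\]
which are bijective on cohomology. By \eqref{eq:dual}, these are morphisms in both directions between $M_{a\cup i}\ot M_\emptyset$ and $M_a\ot M_i$. So the two motives are isomorphic, and by induction
\[
M_a\simeq M_\emptyset\ot\bigotimes_{i\in a}(M_i\ot M_\emptyset^\vee).
\]
Write $\Psi_j=\Phi(a_j)$. Every $i$ lies in exactly $r$ of the $a_j$. Hence $\bigotimes_jM_{a_j}\simeq(M_\emptyset\ot M_\Sigma)^{\ot r}\simeq O(-r)$. The composite $O(-r)\to h(X)^{\ot2r}\to h(X)$ is a cycle whose class is a unit times $x_1\cdots x_{2r}$.
\end{proof}

\subsection{Tate classes}
We pass to finite fields by lifting products of eigenvectors, following the idea of Milne \cite{Milne}. Assume $\ell\ne p$.

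\begin{ppn}\label{ppn:tate}
Let $X$ be a smooth projective variety over $\kappa$. Let $x_1,\dots,x_{2r}\in H^1(X_{\ol\kappa},O)$ be eigenvectors of Frobenius whose eigenvalues $\alpha_j$ generate number fields unramified at $\ell$. If $q^{-r}\prod\alpha_j$ is a root of unity, then $x_1\cdots x_{2r}$ is algebraic.
\end{ppn}

\begin{proof}
Choose $E$ as in subsection \ref{ss:cm}, containing the $\alpha_j$, such that $p$ splits in $K$ and the residue degree of $p$ in $E$ is divisible by $[\kappa:\F_p]$. For the last condition, adjoin the roots of unity of order a primitive prime divisor of $p^n-1$, where $n$ is a large multiple of $[\kappa:\F_p]$.

Let $w$ be a place of $E$ above $p$, with decomposition group $G_w\not\ni\iota$. For a coset $\mathfrak c=G_w\sigma$, put
\[
n_j(\mathfrak c)=|G_w|\,w(\sigma\alpha_j)/w(q).
\]
These are integers in $[0,|G_w|]$, and they satisfy $n_j(\mathfrak c)+n_j(\iota\mathfrak c)=|G_w|$ and $\sum_jn_j(\mathfrak c)=r|G_w|$. From each pair $\{\mathfrak c,\iota\mathfrak c\}$ choose one coset $\mathfrak c$ and arrange its elements in a circle. Let $\Psi_1\cap\mathfrak c,\Psi_2\cap\mathfrak c,\dots$ be consecutive arcs of lengths $n_1(\mathfrak c),n_2(\mathfrak c),\dots$. This defines CM types with $\sum\Psi_j=rG$ and $|\Psi_j\cap\mathfrak c|=n_j(\mathfrak c)$ for all $\mathfrak c$.

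Let $z_j$ generate the $1$-part of $H^1(B_{\Psi_j},O)$. By Proposition \ref{ppn:hodge}, $z_1\times\dots\times z_{2r}$ is algebraic. By specialization it remains algebraic on the product of the reductions $\ol B_j$ of the $B_{\Psi_j}$ at a place above $w$. By the Shimura-Taniyama formula and Kronecker's theorem, $z_j$ and $x_j$ have the same Frobenius eigenvalue over a sufficiently large finite field. The map $H^1(\ol B_j,O)\to H^1(X_{\ol\kappa},O)$ sending $z_j$ to $x_j$ and the other eigenlines to zero thus commutes with Frobenius. By Tate's theorem \cite{Tate}, it comes from $\Hom(\Alb X_{\ol\kappa},\ol B_j)\ot O$. Applying these correspondences and restricting to the diagonal proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
By faithful flatness, it suffices to show that the given class is algebraic with coefficients in $O$, for each allowed prime $\ell$.

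In Theorem \ref{thm3}, $H^1(B,O)$ has a basis of eigenvectors for the complex multiplication, or for Frobenius. Their products form a basis of the cohomology. In case (i), each eigenvector has a type for a suitable field $E$. A Hodge class involves only products all of whose conjugates are of Hodge type $(r,r)$, and this is the condition $\sum\Psi_j=rG$ of Proposition \ref{ppn:hodge}. In case (ii), a Tate class involves only products as in Proposition \ref{ppn:tate}.

In Theorem \ref{thm2}, we decompose the class by Lemma \ref{lem:fermat}. Each component is a multiple of an exterior product of eigenvectors on curves, and is an $O$-linear combination of Hodge or Tate classes. In case (i) the eigenlines are defined over $\Q(\zeta_d)$, and in case (ii) the Frobenius eigenvalues lie in $\Q(\zeta_{pd})$. So the same two propositions apply to the non-zero components.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
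The conditions are necessary, because a morphism defined over a finite field commutes with the Frobenius of that field.

(i) Put $\Lambda_0=\Z[\zeta_{pd},1/6pd]$. Given a maximal ideal of $\Lambda_0$, choose $O$ dominating the localization at it. By Lemma \ref{lem:fermat}, $M$ and $M'$ are monomials in $\Chow(\ol\kappa,O)$, and so is $M^\vee\ot M'$. The cohomology of the latter is generated by an exterior product of Frobenius eigenvectors on curves, with eigenvalues in $\Q(\zeta_{pd})$. If $\alpha(M)/\alpha(M')$ is a root of unity, this generator is algebraic by Proposition \ref{ppn:tate}. We obtain a morphism $M\to M'$ which is bijective on cohomology, and by symmetry one in the other direction. So $M\simeq M'$ over $O$ by Lemma \ref{lem:inv}.

Morphism groups commute with extension of coefficients. By faithful flatness at each maximal ideal, we conclude that in $\Chow(\ol\kappa,\Lambda_0)$ both $M$ and $M'$ have endomorphism ring $\Lambda_0$, and that the composition
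\[
\Hom(M',M)\ot_{\Lambda_0}\Hom(M,M')\to\End(M)=\Lambda_0
\]
is bijective. Thus $\Hom(M,M')$ is an invertible $\Lambda_0$-module. It becomes free over $\Lambda$, which gives $u\colon M\to M'$ and $u'\colon M'\to M$ with $u'u=1$. Then $uu'$ is a non-zero idempotent of $\Lambda$, hence is $1$.

(ii) Let $u$ be an isomorphism over $\ol\kappa$, given by (i). The Frobenius endomorphisms of $M$ and $M'$ are the scalars $\alpha(M)$ and $\alpha(M')$ \cite[Theorem 1.2, Corollary 6.2]{OT}. So the Frobenius element of $\mathrm{Gal}(\ol\kappa/\kappa)$ multiplies $u$ by $(\alpha(M)/\alpha(M'))^{\pm1}=1$. Chow groups with coefficients in a field of characteristic zero satisfy Galois descent. Hence $u$ and $u^{-1}$ are defined over $\kappa$. \qed

\begin{rmk}\label{rmk:descent}
Suppose $\alpha(M)=\alpha(M')$. The integral isomorphism of (i) is defined over some finite extension of $\kappa$, and descending it by the trace requires division by the degree of that extension. Our construction gives no control of this degree.
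\end{rmk}

\end{document}
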